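# HOLOMORPHIC VECTOR BUNDLES OVER COMPACT QUOTIENTS OF SL(2,ℂ)

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We determine which topological vector bundles over a compact quotient of $SL(2,\mathbb C)$ carry a holomorphic structure, and we resolve all coherent sheaves on such a quotient by vector bundles.

## 1. Introduction

Let $\Gamma$ be a discrete cocompact subgroup of $G=SL(2,\mathbb C)$. The quotient $X=G/\Gamma$ is a compact complex threefold with trivial tangent bundle. It is not Kähler and contains no hypersurface [12]. We ask which holomorphic vector bundles exist on $X$.

The obvious ones are the flat bundles, induced by representations of $\Gamma$. Winkelmann [21] studied these on general parallelizable manifolds and classified the irreducible ones on quotients of semisimple groups. His classification rests on superrigidity, and the quotients of $SL(2,\mathbb C)$ are the case it leaves out. The stability of flat bundles was analysed in [6]. Flat bundles have vanishing rational Chern classes, so they account for few topological types.

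We solve the existence problem on $X$ for every $\Gamma$ and in every rank. *A topological complex vector bundle over $X$ admits a holomorphic structure if and only if its first Chern class is a torsion class. In rank at least two this structure can be chosen non-flat* (thm. 2). It follows that every topological principal bundle with simply-connected complex structure group has a holomorphic structure (cor. 2).

For rank two bundles on $\mathbb P_3$ the existence problem was solved by Atiyah and Rees [2], and for projective threefolds it was treated by Bănică and Putinar [4]. Their constructions use ample line bundles. Work on non-algebraic manifolds has concentrated on surfaces (see e.g. [18]), where the Chern classes of holomorphic bundles must satisfy an inequality.

Our second result is that *every coherent sheaf on $X$ has a finite resolution by vector bundles* (cor. 3). This holds on all compact complex surfaces (Schuster [16]), but fails on general tori of dimension three (Voisin [20]). We deduce it from a criterion (thm. 3) which also applies to torsion-free sheaves on arbitrary compact twistor spaces.

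Curves serve as the substitute for ample divisors. We show that *every class in $H_2(X,\mathbb Z)$ is the class of a smooth connected complex curve* (cor. 1). The first curve of genus at least two in such a quotient was found in [5]. Lin and Marković [14] then realized every discrete faithful representation of a surface group by a holomorphic system, and so obtained maps from curves of large genus to every $X$. We need arbitrary homology classes, embedded curves and control of their normal bundles, and therefore give a different construction.

We glue hypergeometric systems along the edges of a large polyhedron. The pants decompositions come from Gallo, Kapovich and Marden [9]. Solving a monodromy problem by opening nodes is an idea familiar from Traizet's work on minimal surfaces [19]. To pass from curves to bundles we use Serre's construction and the multiple structures of Ferrand [8] and Bănică–Forster [3].

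## 2. Generalities

The group $\Gamma$ may have torsion. The left action of $G$ identifies $TX$ with $X\times\mathfrak g$. On $\mathfrak g$ we put $\langle A,B\rangle=\frac12\operatorname{tr}AB$, $q(A)=\langle A,A\rangle$ and $\sigma=\operatorname{diag}(1,-1)$. Since $G$ is 2-connected, $H_i(X,\mathbb Z)=H_i(\Gamma,\mathbb Z)$ for $i\le2$.

A *curve* is a compact complex subspace of pure dimension one, not necessarily reduced. A general translate of a curve is disjoint from any given curve, and likewise for germs. We use this freely to form disjoint unions.

Cosets of finite index subgroups of $\Gamma$ are Zariski-dense in $G$. The elements of finite order have only finitely many traces, and all other elements are loxodromic. For a loxodromic $\gamma\in\Gamma$ the centralizer $T_\gamma\simeq\mathbb C^*$ has a compact orbit $\Theta_\gamma=T_\gamma/(T_\gamma\cap\Gamma)\subset X$, which is an elliptic curve. The covering $G/(T_\gamma\cap\Gamma)\to X$ is injective near this orbit. Hence the translates $x\Theta_\gamma$ are pairwise disjoint for $xT_\gamma$ in a small open subset of $G/T_\gamma$.

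**Lemma 1.** *The Chern class of a holomorphic line bundle on $X$ is torsion. Every torsion class in $H^2(X,\mathbb Z)$ is the Chern class of a flat line bundle with finite monodromy.*

*Proof.* Represent the real Chern class by an $SU(2)$-invariant real $(1,1)$-form. On the Stein manifold $G$ this form equals $dd^c\varphi$ with $\varphi$ invariant under $SU(2)$. For $\gamma\in\Gamma$ the function $\varphi(x\gamma)-\varphi(x)$ is the real part of a holomorphic function. Averaging over $SU(2)$ shows that it is constant. Thus $d^c\varphi$ descends to $X$ and the form is exact. The second assertion follows from the Bockstein sequence for $\mathbb Z\to\mathbb Q\to\mathbb Q/\mathbb Z$. □

From now on $\Lambda$ denotes a flat line bundle with finite monodromy. The action of $G$ lifts to $\Lambda$. If a curve $Y$ is a local complete intersection, we put
$$M_Y=\omega_Y\otimes\Lambda^{-1}=\det N_Y\otimes\Lambda^{-1}.$$

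## 3. An existence criterion

**Lemma 2.** *There is a disjoint union $Y'$ of elliptic curves, on each of which $\Lambda$ is trivial, such that $H^1(X,\Lambda)\to H^1(Y',\Lambda)$ is injective.*

*Proof.* Let $\Gamma_1\subset\Gamma$ be a torsion-free subgroup of finite index on which the monodromy is trivial, and let $X_1=G/\Gamma_1$. Then $H^1(X,\Lambda)$ injects into $H^1(X_1,\mathcal O)$. By [1] the latter space has the same dimension as $\operatorname{Hom}(\Gamma_1,\mathbb C)$.

Let $\varphi:\Gamma_1\to\mathbb C$ be a homomorphism with $\varphi(\gamma)\ne0$. On any translate $\Theta$ of $\Theta_\gamma\subset X_1$ it defines a non-zero class in $H^1(\Theta,\mathbb C)$ which vanishes on the unit circle of $T_\gamma$. This is not the class of a holomorphic 1-form, so it remains non-zero in $H^1(\Theta,\mathcal O)$. Consequently $\operatorname{Hom}(\Gamma_1,\mathbb C)\to H^1(X_1,\mathcal O)$ is bijective, and every non-zero element of $H^1(X,\Lambda)$ is non-zero on all translates of some elliptic curve.

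A line bundle of degree zero on an elliptic curve is trivial if its $H^1$ is non-zero. Since $H^1(X,\Lambda)$ is finite-dimensional, finitely many curves suffice. □

Let $Y_*$ be the disjoint union of two translates of $Y'$.

**Proposition 1.** *Let $Y$ be a non-empty local complete intersection curve, disjoint from $Y_*$, such that $M_Y$ is generated by $r-1$ sections. Put $Z=Y\cup Y_*$. Then there is an exact sequence*
$$0\to\mathcal O^{r-1}\to E\to I_Z\otimes\Lambda\to0 \tag{1}$$
*with $E$ locally free. The bundle $E$ admits no flat holomorphic connection.*

*Proof.* In the exact sequence
$$\operatorname{Ext}^1(I_Z\otimes\Lambda,\mathcal O)\to H^0(M_Z)\to H^2(X,\Lambda^{-1})$$
the last map is dual to the restriction $H^1(X,\Lambda)\to H^1(Z,\Lambda)$. It is therefore already surjective on the sections supported on either half of $Y_*$. Hence each given section of $M_Y$ extends to an element of its kernel with no zero on $Y_*$. The resulting $r-1$ extension classes generate $\mathcal Ext^1(I_Z\otimes\Lambda,\mathcal O)=M_Z$. By Serre's criterion the extension is locally free.

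The $r-1$ sections of $E$ are linearly independent, but become dependent along $Z$. This is impossible in a flat bundle ([21], prop. 8). □

## 4. Representations of surface groups

Let $\Delta$ be the boundary complex of a convex simplicial polytope in $\mathbb R^3$ with $g+1$ vertices. It has $3g-3$ edges. Take one pair of pants for each face and glue them according to the edges. This gives a closed oriented surface $\Sigma_\Delta$ of genus $g\geq3$, with one *cuff* for each edge.

**Definition 1.** *A homomorphism from a surface group to $\Gamma$ is* good *for a pants decomposition if it maps every cuff to a loxodromic element and is irreducible on every pair of pants.*

**Lemma 3.**

1. *Every class in $H_2(\Gamma,\mathbb Z)$ equals $\rho_*[\Sigma_\Delta]$ for some $\Delta$ and some good surjective $\rho:\pi_1(\Sigma_\Delta)\to\Gamma$. Its negative can be represented with the same $\Delta$.*
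2. *Every class in $H_1(\Gamma,\mathbb Z/2)$ is the image of a cuff under some good $\rho:\pi_1(\Sigma_\Delta)\to\Gamma$.*

*Proof.* (1) Represent the class by a closed connected surface. By adding handles we make $\rho$ surjective and the genus at least three. By [9], Part A, every non-elementary representation has a pants decomposition whose pants groups map onto Schottky groups of rank two. Then $\rho$ is good for this decomposition. Connected trivalent graphs of equal genus are related by Whitehead moves [10]. It therefore suffices to realize each move by a good decomposition.

A move takes place in a four-holed sphere with boundary loops $a,b,c,d$, where $abcd=1$. It replaces the cuff $e=ab$ by $be^nce^{-n}$, and we may choose $n$. Write $\rho(e)=\operatorname{diag}(\mu,\mu^{-1})$. The new cuff has trace
$$b_{11}c_{11}+b_{22}c_{22}+\mu^{2n}b_{21}c_{12}+\mu^{-2n}b_{12}c_{21}.$$
The off-diagonal entries of $\rho(b)$ and $\rho(c)$ are non-zero by irreducibility, so this trace tends to infinity. A pair of pants with boundary traces $x,y,z$ is reducible only if $x^2+y^2+z^2-xyz=4$. Thus large $n$ will do. Reversing the orientation gives the negative class.

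(2) By Zariski-density there are $\gamma$ in the given class and $\delta\in\Gamma$ such that $\gamma,\delta,\gamma\delta$ are loxodromic and generate an irreducible group. This defines a representation of one pair of pants $P$. Let $\Delta$ be the octahedron. Colour its edges according to the three coordinate planes, and its faces alternately. We obtain a map $\Sigma_\Delta\to P$ which is a homeomorphism on each pair of pants, and we pull back the representation. □

## 5. Curves attached to polyhedra

For a cuff $e$ let $\epsilon_e$ be the flat line bundle on $\Sigma_\Delta$ whose monodromy along a loop $c$ is $(-1)^{c\cdot e}$.

**Theorem 1.** *Let $\rho:\pi_1(\Sigma_\Delta)\to\Gamma$ be good. Then there are a smooth curve $C\subset X$ and an orientation-preserving homeomorphism $\Sigma_\Delta\to C$ inducing $\rho$, with the following properties.*

1. *The normal bundle $N$ is generated by its sections, and $\operatorname{Hom}(N,\mathcal O_C)=0$.*
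2. *Some elliptic curve meets $C$ in exactly one point, and is not tangent to $C$ there.*
3. *There is a line bundle $L$ with $L^2\simeq K_C\otimes\Lambda^{-1}$ such that $H^0(L)=0$ and $N\otimes L$ has a section without zeros. The same holds for every $L\otimes\epsilon_e$.*

**Corollary 1.** *Every class in $H_2(X,\mathbb Z)$ is the class of a smooth connected curve.*

In this section we construct immersions. The proof of the theorem is completed in the next two sections.

For $p=(p_0,\dots,p_g)\in\mathfrak g^{g+1}$ and an oriented edge $e=ij$ put $A_e=p_j-p_i$. For a face $v$ let $\Pi_v$ be the span of its three edge vectors. The Hermitian matrices form a Euclidean 3-space in $\mathfrak g$. By Dehn's rigidity theorem [7], the map $p\mapsto(q(A_e))_e$ is a submersion at every realization of $\Delta$ as a convex polytope in this space. Its nearby fibres have dimension six, so they are locally orbits of the group of motions $G\ltimes\mathfrak g$.

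Let $\gamma_e\in\Gamma$ be the image of the cuff $e$, and choose $\sigma_e\in\operatorname{Lie}T_{\gamma_e}$ with $q(\sigma_e)=1$. The set
$$\Xi=\{\langle\sigma_e,\operatorname{Ad}(\gamma)\sigma_{e'}\rangle^2 : e,e'\text{ edges},\ \gamma\in\Gamma\}$$
is closed and discrete. Indeed, a bound on one of these numbers bounds the distance between the two axes in hyperbolic space, and this leaves finitely many double cosets $\langle\gamma_e\rangle\gamma\langle\gamma_{e'}\rangle$. A general convex realization $p^*$ therefore satisfies:

- (a) $A_e\notin\Pi_v$ unless $e$ is an edge of $v$;
- (b) $\langle A_e,A_{e'}\rangle^2/\bigl(q(A_e)q(A_{e'})\bigr)\notin\Xi$ for $e\neq e'$;
- (c) no dihedral angle is a right angle.

Let $l_e$ be its edge lengths and $n$ a large number. Choose $\lambda_e=nl_e+O(1)$ such that $\exp(2\pi i\lambda_e)$ is an eigenvalue of $\gamma_e$. Then $\lambda_e\notin\mathbb R$. By the submersion property there is a complex configuration $p^0$ with $q(A_e)=\lambda_e^2$ and $p^0/n\to p^*$. For large $n$ it satisfies (a) and (b), and $q$ is non-degenerate on every $\Pi_v$.

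For each face $v$ let $P_v$ be a projective line with three marked points, labelled by the edges of $v$. At these points choose Möbius coordinates with disjoint closed unit discs. If $e$ separates $v$ and $v'$, we denote the two coordinates by $z$ and $w$, and orient $e$ as part of the boundary of $v$. Gluing by $zw=t_e$ for all $e$ gives a family $\mathcal C$ of curves $C_t$ over a polydisc. The curve $C_0$ has one node for each edge. Near the node $e$ the functions $(z,w,t')$ are coordinates on $\mathcal C$, where $t'=(t_a)_{a\ne e}$.

A section of $\omega_{C_t}$ is determined by its periods over the cuffs. These are subject only to the condition that they sum to zero around each face. Hence there is a unique section $A$ of $\mathfrak g\otimes\omega_{C_t}$, holomorphic in $(p,t)$, with
$$\frac1{2\pi i}\oint_{|z|=1}A=A_e\quad\text{for all }e.$$
At $(p^0,0)$ it has no zeros, and $x\mapsto[A(x)]$ is an isomorphism $P_v\to\mathbb P(\Pi_v)$ sending the node $e$ to $[A_e]$. We study the equation $dF=AF$ on $C_t$.

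**Claim 1.** *At the node $e$ there are holomorphic germs $H(z,w,p,t')\in G$ and $\lambda(p,t)\in\mathbb C$, with $\lambda(p^0,0)=\lambda_e$, such that $Hz^{\lambda\sigma}$ solves $dF=AF$. For $z=w=0$ one has $A_e=\lambda H\sigma H^{-1}$.*

*Let $H_z=(\partial_zH)H^{-1}$ and $H_w=(\partial_wH)H^{-1}$ at the base point. If $n$ is large, then*
$$\partial\lambda/\partial t_e\ne0,\qquad H_w\notin\Pi_v,\qquad H_z\notin\Pi_{v'},$$
*and $A_e,H_z,H_w$ are linearly independent.*

*Proof.* After a conjugation depending holomorphically on $p$ we have $A_e=\lambda_0\sigma$. Write
$$A=\hat A\,\frac{dz}z,\qquad \hat A=\begin{pmatrix}\lambda_0+\alpha&\beta\\ \gamma&-\lambda_0-\alpha\end{pmatrix},\qquad D=z\partial_z-w\partial_w,$$
where $\alpha,\beta,\gamma$ vanish for $z=w=0$. The line spanned by $(1,u)^T$ is invariant if
$$(D+2\lambda_0)u=\gamma-2\alpha u-\beta u^2 .$$
The operator $D+2\lambda_0$ multiplies $z^jw^k$ by a number of modulus at least $2|\operatorname{Im}\lambda_0|$. The equation is therefore solved by contraction in the Banach algebra of absolutely convergent series on a small bidisc. A second invariant line, spanned by some $(u',1)^T$, is found in the same way. This transforms $\hat A$ into a diagonal matrix $b\sigma$. Write $b=\lambda+Dh$, where $\lambda$ consists of the terms $(zw)^k$. A further gauge transformation by $\exp(h\sigma)$ gives
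$$DH=\hat AH-\lambda H\sigma,\qquad H|_{z=w=0}=1.\tag2$$

At the base point write $\hat A=\lambda_e\sigma+zB+wB'+\cdots$. There is no $zw$-term, since the period does not depend on $t$. The plane $\Pi_v$ is spanned by $\sigma,B$, and $\Pi_{v'}$ by $\sigma,B'$. Denote the upper and lower off-diagonal entries by the indices $\pm$, and put $R\wedge S=R_+S_--R_-S_+$. Thus $R\wedge S\ne0$ means that $\sigma,R,S$ are independent.

Comparing the coefficients of $z$, $w$ and $zw$ in (2) gives
$$(H_z)_\pm=\frac{B_\pm}{1\mp2\lambda_e},\qquad (H_w)_\pm=\frac{-B'_\pm}{1\pm2\lambda_e},\qquad 2\frac{\partial\lambda}{\partial t_e}=B\wedge H_w+B'\wedge H_z.$$
Hence
$$\frac{\partial\lambda}{\partial t_e}=B\wedge H_w=B'\wedge H_z=\frac{B_+B'_-}{2\lambda_e-1}+\frac{B_-B'_+}{2\lambda_e+1},$$
$$H_z\wedge H_w=\frac{B_-B'_+}{(2\lambda_e+1)^2}-\frac{B_+B'_-}{(2\lambda_e-1)^2}.$$
As $n\to\infty$, the ratio $B_+B'_-/(B_-B'_+)$ tends to $\exp(\pm2i\vartheta)$, where $\vartheta$ is the dihedral angle of $p^*$ at $e$. By (a) and (c) this limit is not $\pm1$. So both expressions are non-zero for large $n$. □

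Fix such an $n$. By the implicit function theorem there is a holomorphic germ $p(t)$ with $p(0)=p^0$ such that $\lambda(p(t),t)=\lambda_e$ at every node $e$. From now on $p=p(t)$. Claim 1 shows that
$$q(A_e)=\lambda_e^2+t_e\cdot(\text{a unit}).\tag3$$

On the pair of pants $v$ the monodromy of $dF=AF$ has the same boundary traces as $\rho$. By irreducibility the two representations are conjugate. So there is a multivalued $G$-valued solution $F_{v,t}$ whose monodromy is exactly that given by $\rho$. It is unique up to sign, and we choose it holomorphic in $t$. It defines an immersion $f_{v,t}=F_{v,t}\Gamma$ into $X$.

Suppose that all $t_e\ne0$. A choice of the logarithms $\log t_e$ determines a marking $\Sigma_\Delta\to C_t$, different choices being related by Dehn twists. With this marking the $F_{v,t}$ are equivariant maps on the parts of the principal $\Gamma$-bundle defined by $\rho$. On one sheet over the neck $e$ we have
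$$F_{v,t}=Hz^{\lambda_e\sigma}c(t),\qquad F_{v',t}=Hw^{-\lambda_e\sigma}c'(t),\qquad \log z+\log w=\log t_e,$$
where $c,c'$ are holomorphic near $t=0$.

Both $c$ and $c'$ conjugate $\gamma_e$ to $\exp(2\pi i\lambda_e\sigma)$. Thus $c=\exp(h_e\sigma)c'$ for a holomorphic function $h_e$, and the two solutions agree if $\lambda_e\log t_e+h_e(t)\in2\pi i\mathbb Z$. Put
$$\tau_e=t_e\exp(h_e/\lambda_e),\qquad Q_e=\exp(2\pi i\mathbb Z/\lambda_e).$$
The $\tau_e$ are coordinates near $t=0$. Since $\lambda_e\notin\mathbb R$, the group $Q_e$ is discrete in $\mathbb C^*$ and accumulates at $0$. Call $t$ *admissible* if $\tau_e\in Q_e$ for all $e$. For small admissible $t$ and suitable logarithms, the pieces fit together to a holomorphic immersion $f_t:C_t\to X$ inducing $\rho$.

The matrix $c(t)c(0)^{-1}$ is diagonal, and we absorb it into $H$. This does not change $H_z$ or $H_w$. On the neck $e$ we then have
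$$f_t(z,w)=\Phi_e(z,w,t',\lambda_e\log z),\qquad \Phi_e(z,w,t',\zeta)=H(z,w,t')\exp(\zeta\sigma)c(0)\Gamma, \tag4$$
where $\zeta\in\mathbb C/2\pi i(\mathbb Z+\lambda_e\mathbb Z)$. As $\zeta$ varies, $\Phi_e$ traces out a translate $\Theta_e(z,w,t')$ of $\Theta_{\gamma_e}$. The curve $\Theta_e=\Theta_e(0,0,0)$ has tangent direction $A_e$.

## 6. Removing double points

Number the edges. We say that a statement holds for *almost all* $t$ if it holds for all sufficiently small $\tau_1\in Q_1$, all $\tau_2\in Q_2$ which are sufficiently small depending on $\tau_1$, and so on. Finitely many such statements hold simultaneously for almost all $t$. By induction on the number of variables, a non-zero holomorphic germ is non-zero for almost all $t$.

**Proposition 2.** *For almost all $t$ the map $f_t$ is an embedding with property (2) of thm. 1.*

*Proof.* For injectivity, by compactness it suffices to treat each pair $x,y\in C_0$ separately. We must find neighbourhoods of $x$ and $y$ in $\mathcal C$ such that, for almost all $t$, distinct points of $C_t$ taken from them have distinct images.

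*Case 1: $x=y$.* At a smooth point this is clear. At a node, claim 1 shows that $(z,w)\mapsto H$ induces a local biholomorphism to the quotient of $G$ by the diagonal torus. So the curves $\Theta_e(z,w,t')$ are pairwise disjoint for fixed $t'$, and (4) applies.

*Case 2: $x$ and $y$ are distinct nodes $e,e'$.* If $u\Gamma\in\Theta_e$, then $\operatorname{Ad}(u^{-1})A_e\in\pm\lambda_e\operatorname{Ad}(\Gamma)\sigma_e$. Hence $\Theta_e\cap\Theta_{e'}=\emptyset$ by (b).

For the remaining cases consider the velocity $\xi_a=(\partial_{t_a}F_{v,t})F_{v,t}^{-1}$ at $t=0$. It is a single-valued function on $P_v$ minus the nodes, because the monodromy is constant. By (4) it extends holomorphically over each node $e\ne a$. Its value there is the velocity of $\Theta_e(0,0,t')$, modulo $A_e$.

If $a$ is an edge of $v$, then substituting $w=t_a/z$ in (4) shows that $\xi_a=H_w/z+\text{const}$ on $P_v$, and symmetrically on the other side of $a$. By claim 1 the residue does not lie in the plane of the face.

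Say that $a$ *separates* $x$ and $y$ if its node differs from both points and $A(x)$, $A(y)$, $\xi_a(x)-\xi_a(y)$ are independent. We have just seen that two distinct points of $P_v$ are separated by every edge of $v$ whose node differs from both.

*Case 3: $x\in P_v$ and $y\in P_{v'}$ are distinct smooth points.* We may assume that they have the same image at $t=0$. The two image germs are different, as their tangent directions show. So their intersection is isolated, and the $t$ for which they meet form an analytic germ. We only need to show that this germ is proper. For $v=v'$ this follows from the existence of a separating edge.

For $v\ne v'$ set $t_a=0$ for all edges of $v$ and $v'$. The two triangles then keep their side lengths. Therefore $f_{v,t}=u(t)f_{v,0}$ and $f_{v',t}=u'(t)f_{v',0}$, where $u,u'\in G$ are the rotations of the triangles. By (3), $p(t)$ runs, up to motions, through all nearby configurations in which these triangles have the given side lengths.

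If $v,v'$ have no common edge, then $u^{-1}u'$ takes all values near $1$, and a general value makes the germs disjoint. If they share the edge $e$, it takes all values $\exp(sA_e)$ with $s$ small. Any small $s\neq0$ makes the germs disjoint, since $A(x),A(y),A_e$ are independent.

*Case 4: $x\in P_v$ is a smooth point and $y$ is the node $e$.*

**Claim 2.** *At least two edges separate $x$ and $y$.*

*Proof.* If $e$ is an edge of $v$, take the other two edges of $v$. Otherwise let $A_e=p_j-p_k$ with $j\notin v$. On $P_v$ we have $A(x)=\sum_{i\in v}c_ip_i$ with constants $c_i$ of sum zero. The function $m(p)=\langle\sum c_ip_i,\,p_j-p_k\rangle$ is invariant under motions. Hence at $p^0$
$$dm=\sum_a\mu_a\,dq(A_a)$$
for some numbers $\mu_a$.

Let $a\neq e$ be an edge not belonging to $v$. Along the $t_a$-axis only the length of $a$ changes, and it has non-zero derivative by (3). The derivative of $m$ along this axis is
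$$\langle\xi_a(x)-\xi_a(y),[A(x),A_e]\rangle .$$
So $a$ separates $x$ and $y$ if $\mu_a\ne0$.

Suppose that there is at most one such edge with $\mu_a\neq0$. By (a), $A(x)$ is not parallel to $A_e$. Differentiating in $p_j$ then shows that there is one such edge $a=jl$, with $l\ne k$, and that
$$A(x)=2\mu_e(p_j-p_k)+2\mu_a(p_j-p_l).$$
If $l\notin v$, differentiating in $p_l$ gives $\mu_a=0$. If $k\notin v$, differentiating in $p_k$ makes $A(x)$ parallel to $A_e$. Thus $k,l\in v$. Reducing modulo $\Pi_v$ gives $\mu_e+\mu_a=0$. Then $A(x)$ is parallel to $p_k-p_l$, so $x$ is a node, a contradiction. □

There are finitely many $\zeta_0$ with $\Phi_e(0,0,0,\zeta_0)=f_{v,0}(x)$, and we treat them one at a time. Near $(\zeta_0,x)$ the equation $\Phi_e(z,w,t',\zeta)=f_{v,t}(x')$, with $t_e=zw$, determines $\zeta$ and $x'$ as holomorphic functions of $(z,w,t')$. It leaves one equation $\ell(z,w,t')=0$. By claim 2 there are edges $a<b$, different from $e$, with $\partial\ell/\partial t_a\ne0\ne\partial\ell/\partial t_b$ at the origin.

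Put $\tilde z=z\exp(-\zeta/\lambda_e)$ and $\tilde w=\tau_e/\tilde z$, and regard $\ell$ as a function of the coordinates $(\tilde z,\tilde w,\tau')$. This change of coordinates has diagonal linear part. So $\partial\ell/\partial\tau_a$ and $\partial\ell/\partial\tau_b$ vanish nowhere on a small closed polydisc. By (4), a double point requires
$$\tilde z,\tilde w\in Q_e,\qquad \tilde z\tilde w=\tau_e,\qquad \ell(\tilde z,\tilde w,\tau')=0.\tag5$$

Suppose $e<b$. Once the variables before $\tau_b$ are fixed, only finitely many pairs $(\tilde z,\tilde w)$ are possible. For each of them $\ell$ is a non-zero function of the remaining variables. So (5) has no solution for almost all $t$.

Suppose $b<e$. For almost all values of the variables before $\tau_b$, the function $\ell$ is non-zero when all its other arguments vanish. Fix such values. There is then a $\delta>0$ such that $\ell\ne0$ whenever the other arguments have modulus less than $\delta$. Only finitely many $u\in Q_e$ in our polydisc satisfy $|u|\ge\delta$. For small $\tau_b\ne0$, with the later variables zero, $\ell$ is non-zero at $(\tilde z,\tilde w)=(u,0)$ and $(0,u)$ for all these $u$. By continuity it is non-zero at $(u,\tau_e/u)$ and $(\tau_e/u,u)$ when the later variables, which include $\tau_e$, are small. Again (5) has no solution. Thus $f_t$ is injective for almost all $t$.

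For property (2), fix $e$ and consider $\Theta_e(s,s,t')$ with $s^2=t_e$. By case 1 it meets the neck $e$ exactly once and is not tangent to it. By case 2 it misses the other necks. It misses the rest of the curve unless one of finitely many functions $\ell$ from case 4 vanishes at $z=w=s$. But $\ell(s,s,t')\,\ell(-s,-s,t')$ is a non-zero holomorphic germ in $t$. □

Property (1) of thm. 1 holds because $N$ is the cokernel of $A:TC\to\mathfrak g\otimes\mathcal O_C$ and the periods of $A$ span $\mathfrak g$.

## 7. Theta characteristics and multiple structures

*End of the proof of thm. 1.* We prove (3) for all small admissible $t$, using degenerations of spin bundles as in [13].

The monodromies of $\Lambda^{-1}$ along the cuffs form a 1-cocycle on the sphere $\Delta$. They can therefore be written as $\exp2\pi i(r_j-r_i)$ with $r_i\in[0,1)$. Put $m_e=r_j-r_i\in(-1,1)$, and let $\eta$ be the holomorphic 1-form on $C_t$ with cuff periods $2\pi im_e$.

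On the pair of pants $v$, multiply a multivalued flat unit section of $\Lambda^{-1}$ by $\exp(-\int\eta)$. This gives a single-valued frame $\phi_v$. On the neck $e$ we have $|\phi_v|\asymp|z|^{-m_e}$ and $|\phi_{v'}|\asymp|w|^{m_e}$, uniformly in $t$. Hence $\phi_{v'}=\beta_e\phi_v$ with a constant satisfying $|\beta_e|\asymp|t_e|^{m_e}$. Choose $s_e,s'_e$ with
$$s_es_e'=t_e,\qquad s_e/s'_e=-\beta_e.$$
Since $|m_e|<1$, both numbers tend to zero with $t$.

Now regard $(s,s')$ as independent parameters and pull back $\mathcal C$ by $t_e=s_es_e'$. Define a sheaf $\mathcal L$ on this family as follows. Away from the nodes it is the spin bundle $\mathcal O(-1)$ of $P_v$. At the node $e$ it has generators $\sqrt{dz},\sqrt{dw}$ and relations
$$z\sqrt{dw}=s_e\sqrt{dz},\qquad w\sqrt{dz}=s'_e\sqrt{dw}.$$
The relation matrix has determinant $\pm(zw-s_es'_e)$. It is thus injective over the $(z,w)$-plane for every value of the parameters, and $\mathcal L$ is flat over the base.

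For the values chosen above, $\mathcal L$ restricts to a line bundle $L$. The rule $(\sqrt{dz})^2\mapsto dz\otimes\phi_v$ defines an isomorphism $L^2\simeq K_C\otimes\Lambda^{-1}$. Changing the signs of $s_e$ and $s'_e$ replaces $L$ by $L\otimes\epsilon_e$.

The central fibre of $\mathcal L$ is $\mathcal L_0=\bigoplus_v\mathcal O_{P_v}(-1)$. Hence $H^0(L)=0$ by semicontinuity. The cokernel of $A$ extends $N$ over the family, and $N|_{P_v}=\mathcal O(1)\oplus\mathcal O$, where the first summand is the image of $\Pi_v$. Therefore $H^1(N\otimes\mathcal L_0)=0$, and sections of $N\otimes\mathcal L_0$ extend to nearby fibres.

Extend a section which is non-zero on every $P_v$. It has no zeros away from the nodes. At a node it has the form $\nu\sqrt{dz}+\nu'\sqrt{dw}$, where the values of $\nu,\nu'$ span $\Pi_v/\mathbb CA_e$ and $\Pi_{v'}/\mathbb CA_e$. So $\nu,\nu'$ is a local frame of $N$, and the section has no zeros on nearby smooth fibres. □

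Let $C$ be as in thm. 1. A line bundle of degree at most one on $C$ which is generated by its sections is trivial. By property (1) it follows that $\operatorname{Hom}(N,\Lambda(x))=0$ for all $x\in C$. By Serre duality,
$$N\otimes K_C\otimes\Lambda^{-1}\ \text{ is generated by its sections and has }H^1=0.\tag6$$
A general section of this rank two bundle has no zeros.

A section of $N\otimes L$ without zeros gives a surjection $I_C\to L$. Its kernel $I_2$ defines a *double structure of type $L$*. There is an exact sequence
$$0\to L^2\to I_2/I_CI_2\to K_C^{-1}\otimes L^{-1}\to0,$$
which splits if $\deg L>0$. The kernel of a resulting surjection $I_2\to L^2$ defines a *triple structure of type $L$* (see [3], [8]). These curves $Y$, of multiplicity $m=2$ or $3$, have local equations $y^m=z=0$. They satisfy $\omega_Y|_C=K_C\otimes L^{1-m}$.

**Definition 2.** *The following curves and their translates are called* special*:*

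1. *elliptic curves on which $\Lambda$ is trivial;*
2. *double structures of type $K_C\otimes\Lambda^{-1}$ on a curve $C$ as in thm. 1;*
3. *triple structures on such a curve whose type is one of the bundles in thm. 1 (3).*

**Lemma 4.** *If $Y$ is special, then $M_Y$ is trivial. If $\Lambda=\mathcal O$ and $Y$ has multiplicity two or three, then $h^0(\mathcal O_Y)=g+1$.*

*Proof.* The elliptic case is clear. Otherwise let $Y'\subset Y$ be the structure of multiplicity $m-1$. Dualizing $0\to L^{m-1}\to\mathcal O_Y\to\mathcal O_{Y'}\to0$ gives
$$0\to M_{Y'}\to M_Y\to\mathcal O_C\to0 .$$
By duality the section $1$ lifts if $H^0(Y,\Lambda)\to H^0(Y',\Lambda)$ is surjective.

A section of $\Lambda$ on $Y'$ is determined by its restriction to $C$. For $m=3$ this holds because $H^0(L\otimes\Lambda)=H^1(L)^*=0$. Every section of $\Lambda|_C$ is parallel and so extends to a neighbourhood of $C$. This proves surjectivity. For $\Lambda=\mathcal O$ it also gives $h^0(\mathcal O_Y)=1+h^0(K_C)$. □

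Represent $\beta$ and $-\beta$ in $H_2(X,\mathbb Z)$ by curves of the same genus. A special triple structure on the first and a special double structure on the second have total class $\beta$. Thus *every homology class is the class of a disjoint union of two special curves on supports of equal genus.*

**Lemma 5.** *There is a local complete intersection curve $Y_1$ such that $M_{Y_1}$ has degree two and is generated by two sections.*

*Proof.* Take $C$ as in thm. 1 with $\rho$ surjective, and an elliptic curve $\Theta$ meeting it only at $x$, as in property (2). Put $L=K_C\otimes\Lambda^{-1}(x)$. By (6), $N\otimes L$ has a section without zeros whose value at $x$ points along $\Theta$. Let $Z$ be the associated double structure and $Y_1=Z\cup\Theta$. In suitable coordinates at $x$ the ideals of $Z$, $\Theta$ and $Y_1$ are $(y^2,z)$, $(u,z)$ and $(uy^2,z)$.

For $M=M_{Y_1}$, adjunction gives $M|_C=\mathcal O_C$ and $M|_\Theta=\Lambda^{-1}(2x)$. So $\deg M=2$. Moreover $M|_Z$ is trivial, since $H^1(L)=0$.

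Suppose that $\Lambda$ is non-trivial. Then $\Lambda|_C$ is non-trivial and $H^1(L(-x))=0$. Hence $H^0(M|_Z)\to H^0(M|_{Z\cap\Theta})$ is surjective, and all sections of $M|_\Theta$ extend to $Y_1$. They generate $M$ along $\Theta$. An extension which is non-zero at $x$ generates $M$ along $C$.

Suppose that $\Lambda=\mathcal O$, and consider $0\to\omega_\Theta\to M\to M|_Z\to0$. The map $H^1(\omega_\Theta)\to H^1(M)$ is injective by duality. So a generator of $M|_Z$ extends to $Y_1$, while the section of $\omega_\Theta$ generates $M$ on $\Theta\setminus\{x\}$.

In both cases $M$ is generated by its sections, hence by two general ones. □

## 8. Bundles of rank two

In rank two the Chern classes do not determine the topological type, and we use a bordism invariant instead.

Let $\Omega$ be the bordism group of closed oriented surfaces $S$ with a map to $X$ and a spin structure on $TS\oplus\Lambda$. Let $E$ be a smooth rank two bundle with an isomorphism $\det E\simeq\Lambda$, and let $S$ be the zero set of a transversal section. Then $TS\oplus E|_S=TX|_S$ is trivialized, and the $SU(3)$-bundle $E\oplus\Lambda^{-1}$ is spin. Hence $S$ defines an element of $\Omega$.

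**Lemma 6.** *If sections of $E_0$ and $E_1$ define the same element of $\Omega$, then there is a smooth isomorphism $E_0\simeq E_1$ compatible with the determinants.*

*Proof.* By general position a bordism can be embedded as a three-dimensional submanifold $W\subset X\times[0,1]$. Its normal bundle $\nu$ has a $Spin^c(4)$-structure with determinant $\Lambda$. Along $\partial W$ this structure is reduced to $U(2)$ by $E_0$ and $E_1$. Since $Spin^c(4)/U(2)=S^3$ is 2-connected, the reduction extends over $W$. So $\nu$ is a complex bundle with determinant $\Lambda$.

Pull $\nu$ back to a tubular neighbourhood of $W$. Outside $W$ the tautological section identifies this bundle with $\mathbb C\oplus\Lambda$. We may therefore extend it by $\mathbb C\oplus\Lambda$ over $X\times[0,1]$. The extension restricts to $E_0$ and $E_1$ at the two ends. □

The spin bordism groups of a point in degrees $0,1,2$ are $\mathbb Z,\mathbb Z/2,\mathbb Z/2$. The Atiyah–Hirzebruch spectral sequence gives a filtration $\Omega\supset\Omega'\supset\Omega''$ with the following standard properties.

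- $\Omega'$ is the kernel of $\Omega\to H_2(X,\mathbb Z)$.
- $\Omega'/\Omega''$ is a quotient of $H_1(X,\mathbb Z/2)$. Changing the spin structure on $S$ by $\xi\in H^1(S,\mathbb Z/2)$ changes its class, modulo $\Omega''$, by the image of the Poincaré dual of $\xi$.
- $\Omega''$ has order at most two. It vanishes if $w_2(\Lambda)\ne0$, because the differential $H_2(X,\mathbb Z/2)\to H_0(X,\mathbb Z/2)$ is evaluation of $w_2(\Lambda)$ (see [17]).

Let $Y$ be a special curve. By prop. 1 it is, in a neighbourhood of its support, the zero scheme of a section of a holomorphic rank two bundle with determinant $\Lambda$. Perturbing the section defines a class $[Y]\in\Omega$.

This class depends only on $Y$. Indeed, two such bundles are locally isomorphic by maps which preserve the sections and induce the identity of $N_Y$. A partition of unity glues these maps to a smooth isomorphism near $Y$. The two identifications of the determinant with $\Lambda$ differ along $Y_{\rm red}$ by a constant. Since $G$ is connected, translation does not change $[Y]$.

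**Proposition 3.** *The classes of special curves generate $\Omega$ as a semigroup.*

*Proof.* Let $\mathcal M$ be the semigroup they generate. It maps onto $H_2(X,\mathbb Z)$, and $\Omega'$ is finite. Hence $\mathcal M$ is a subgroup.

**Claim 3.** *Let $Y,Y'$ be special triple structures on $C$ of types $L$ and $L\otimes\epsilon_e$. Then $[Y']-[Y]$ lies in $\Omega'$, and its image in $\Omega'/\Omega''$ is the class of the cuff $e$.*

*Proof.* Let $s$ be a section of $E$ with zero scheme $Y$. Choose smooth splittings $N=L^{-1}\oplus R$ and $E|_C=L^{-3}\oplus R$, and extend the second one to a neighbourhood. The $R$-component of $s$ vanishes transversally. We can therefore choose tubular coordinates $(y,z)\in L^{-1}\oplus R$ in which this component is $z$. On $z=0$ the other component is $y^3+O(|y|^4)$.

Thus $s$ is homotopic to $(y,z)\mapsto(y^3,z)$ through sections vanishing only on $C$. In this model the determinant is identified with $\Lambda$ by the holomorphic isomorphism $K_C\otimes L^{-2}\simeq\Lambda$.

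Choose a smooth section $\psi$ of $\epsilon_e$ without zeros. Then $h=\psi^2$ is a map $C\to\mathbb C^*$ whose class modulo two is Poincaré dual to $e$. Use $\psi$ to identify the two types. Any two embeddings $L^{-1}\to N$ are homotopic, since $\mathbb C^2\setminus\{0\}$ is 2-connected. Hence the models of $Y$ and $Y'$ differ only by the factor $h^{\pm1}$ in the determinant. They give the same surface, of degree three over $C$, with spin structures differing by the pull-back of $[h]$. The claim follows because three is odd. □

By lemma 3 (2) we obtain $\mathcal M+\Omega''=\Omega$. This finishes the proof if $w_2(\Lambda)\ne0$. If $w_2(\Lambda)=0$, it remains to show that $\Omega''\subset\mathcal M$. We first do this for $\Lambda=\mathcal O$.

By Atiyah and Rees [2], for a holomorphic $SL(2,\mathbb C)$-bundle $E$ on a compact threefold with trivial canonical bundle, the parity of $h^0(E)+h^1(E)$ is a topological invariant. (It is a mod 2 index, and no Kähler assumption is needed.) Let $E$ be given by (1) with $r=2$. Then $h^0(E)=1$, and there is an exact sequence
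$$0\to H^1(\mathcal O)\to H^1(E)\to H^1(I_Z)\to H^2(\mathcal O)\to H^2(E).$$
The last map is dual to $H^1(E)\to H^1(I_Z)\to H^1(\mathcal O)$. The second of these arrows vanishes by lemma 2. Since $h^1(\mathcal O)=h^2(\mathcal O)$, we get
$$h^1(E)=h^1(I_Z)=h^0(\mathcal O_Z)-1.$$

By lemma 6, the rule $[Y]\mapsto h^0(\mathcal O_Y)\bmod2$ therefore defines a homomorphism $\alpha:\mathcal M\to\mathbb Z/2$. By lemma 4 its kernel contains the differences in claim 3, and the sums of two special curves on supports of equal genus. Thus $\ker\alpha+\Omega''=\Omega$. An elliptic curve has $\alpha=1$. Since $|\Omega''|\le2$, it follows that $\mathcal M=\Omega$.

Finally let $\Lambda$ be arbitrary with $w_2(\Lambda)=0$. Take a finite covering $X_1\to X$ on which $\Lambda$ is trivial, and let $\Omega_1\supset\Omega_1''$ be its untwisted bordism groups. The natural map $\Omega_1''\to\Omega''$ is onto. By the preceding paragraph, $\Omega_1=\ker\alpha\oplus\Omega_1''$, and $\ker\alpha$ is generated by combinations of double and triple structures. A double structure on a curve of even genus has $\alpha=1$, and such curves exist since we may add handles in lemma 3. So double and triple structures alone generate $\Omega_1$, for any choice of the curves furnished by thm. 1.

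Choose these curves by applying thm. 1 in $X$ to representations with values in $\pi_1(X_1)$, and lift them. The covering then maps their multiple structures isomorphically to special curves in $X$. Hence $\mathcal M$ contains the image of $\Omega_1$, and in particular $\Omega''$. □

## 9. The existence theorem

**Theorem 2.** *Let $\Gamma\subset SL(2,\mathbb C)$ be a discrete cocompact subgroup, and let $V$ be a topological complex vector bundle of rank $r$ over $X=SL(2,\mathbb C)/\Gamma$.*

*Then $V$ admits a holomorphic structure if and only if $c_1(V)$ is torsion. If $r\ge2$, this structure can be chosen so that it admits no flat holomorphic connection.*

*Proof.* Lemma 1 gives the necessity and the case $r=1$. Choose $\Lambda$ topologically isomorphic to $\det V$.

Let $r=2$. A transversal section of $V$ defines a class in $\Omega$. By prop. 3 this class equals $[Y]+[Y_*]$ for a non-empty disjoint union $Y$ of special curves. By lemma 4 we may apply prop. 1 to $Y$. By lemma 6 the resulting bundle is topologically isomorphic to $V$.

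Let $r\ge3$. Since $X$ has real dimension six and $H^6(X,\mathbb Z)$ is torsion-free, $V$ is determined by its rank and Chern classes [15]. The Todd class of $X$ is $1$ and $c_1(V)$ is torsion. The index theorem therefore shows that $k=c_3(V)/2$ is an integer. After passing to the dual bundle we may assume $k\ge0$.

Let $Y$ be a disjoint union of $k$ translates of the curve $Y_1$ of lemma 5 and of special curves. Choose the latter so that $Z=Y\cup Y_*$ is Poincaré dual to $c_2(V)$. Prop. 1 gives a non-flat bundle $E$ of rank $r$ with $c_1(E)=c_1(V)$ and $c_2(E)=[Z]=c_2(V)$. By Riemann–Roch,
$$\tfrac12c_3(E)=\chi(E)=-\chi(\mathcal O_Z\otimes\Lambda)=\tfrac12\deg\omega_Z=k .$$
Thus $E$ and $V$ are topologically isomorphic. □

**Corollary 2.** *Let $H$ be a connected and simply-connected complex Lie group. Then every topological $H$-principal bundle over $X$ admits a holomorphic structure.*

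*Proof.* A maximal compact subgroup of $H$ is a product of simply-connected simple groups. Each factor contains a subgroup with 5-connected quotient, namely $SU(2)$ for the symplectic groups and a long root $SU(3)$ for the others. So the structure group reduces to a product of copies of $SU(2)$ and $SU(3)$. The inclusion of this product extends holomorphically to its complexification. It remains to apply thm. 2, whose proof gives holomorphically trivial determinants if we take $\Lambda=\mathcal O$. □

**Remark 1.** *All line bundles on $X$ have degree zero with respect to the invariant balanced metric, so the bundles (1) are not stable. We do not decide whether $X$ carries stable bundles which are not flat.*

## 10. Resolutions of coherent sheaves

In this section $X$ is an arbitrary compact connected complex threefold.

**Definition 3.** *A smooth connected curve in $X$ is* free *if it belongs to a smooth proper family $\mathcal C\to S$ of embedded curves, over a manifold $S$, whose evaluation map $\mathcal C\to X$ is a submersion.*

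In such a family the members meeting a given curve form a nowhere dense analytic subset of $S$. Those passing through a given point have codimension at least two.

**Theorem 3.** *Assume that at every point of $X$ the tangent lines of the free curves span the tangent space. Let $\mathcal F$ be a coherent sheaf whose torsion subsheaf is supported in dimension at most one.*

*Then $\mathcal F$ has a resolution $0\to E_3\to E_2\to E_1\to E_0\to\mathcal F\to0$ by holomorphic vector bundles.*

We first show that free curves detect extension classes. The convergence argument is in the spirit of the formal principle of Hirschowitz [11].

**Lemma 7.** *Let $X$ be as in the theorem. Let $\mathcal K$ be a coherent sheaf which is locally free outside an analytic set $B$ of dimension at most one.*

*Then there is a finite product $J$ of ideals of free curves disjoint from $B$ such that $\operatorname{Ext}^1(\mathcal K,\omega_X)\to\operatorname{Ext}^1(\mathcal K,\omega_X/J\omega_X)$ is injective.*

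*Proof.* The source is finite-dimensional and the ideals $J$ form a directed set. So it suffices to split an extension $0\to\omega_X\to\mathcal E\to\mathcal K\to0$ which splits modulo every $J$. The retractions modulo $J$ form non-empty finite-dimensional affine spaces, so their inverse limit is non-empty.

Let $s$ be an element of this limit and put $\mathcal W=\mathcal Hom(\mathcal E,\omega_X)$. At each point $x$ of a free curve disjoint from $B$, the element $s$ defines a formal germ $\hat s_x$ of a section of $\mathcal W$, and in particular a value $s(x)$. The identity theorem on the infinitesimal neighbourhoods of the curve gives:

($*$) If $\hat s_x$ is the Taylor series of a holomorphic section, then so is $\hat s_y$, for the same section, at all points $y$ of a connected piece of the curve through $x$ in its domain.

Fix a point of $X\setminus B$. Choose three families of free curves through it with independent tangent directions. Cut each parameter space down to a surface $S_i$, such that the evaluation is a local biholomorphism at the point in question and the general member misses $B$. On a small ball $U$ we obtain three foliations, with independent tangent fields $\partial_1,\partial_2,\partial_3$. The leaves of the $i$-th foliation whose curves meet $B$ fill a proper analytic subset $B_i\subset U$.

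Trivialize $\mathcal W$ on $U$. Pull $\mathcal W$ back to the $i$-th family and take finitely many generators of its direct image on $S_i$. Their components are holomorphic functions on $U$. Among these let $f_1,\dots,f_k$ be a maximal set which is linearly independent over the meromorphic functions killed by $\partial_i$. Let $D_if$ be the Wronskian of $f_1,\dots,f_k,f$ with respect to $\partial_i$. The operator $D_i$ kills all the components, and its leading coefficient is not identically zero.

By the theorem on formal functions, along a member disjoint from $B$ the element $s$ is a combination of the generators, with formal functions on $S_i$ as coefficients. Hence $D_i\hat s_x=0$ for $x\in U\setminus B_i$.

Let $R\subset U$ be a hypersurface containing the $B_i$ and the zeros of the three leading coefficients. Outside $R$ the symbols of $D_1,D_2,D_3$ have no common non-trivial zero. The system is thus equivalent to an integrable connection there, and its formal solutions converge. Applying ($*$) along the three foliations in turn shows that $s$ is holomorphic on $U\setminus R$.

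Each component of $R$ is generically transverse to one of the foliations, say the $i$-th, and is then not contained in $B_i$. As $s$ is holomorphic on each leaf outside $B_i$, Cauchy's formula along the leaves extends $s$ across this component, outside a proper analytic subset. By Hartogs' theorem $s$ extends to $U$.

These extensions glue on $X\setminus B$, and extend across $B$ because $\mathcal W$ is reflexive. The result is a retraction on a dense set, hence everywhere. □

*Proof of thm. 3.* Let $\mathcal Q$ be the class of coherent quotients of vector bundles. It is closed under direct sums, tensor products and quotients. By compactness a sheaf lies in $\mathcal Q$ if, for each point, it receives a map from a sheaf in $\mathcal Q$ which is surjective at that point. It suffices to show that $\mathcal F\in\mathcal Q$, since the successive kernels are torsion-free and third syzygies are locally free.

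**Claim 4.** *Finite products of ideals of free curves lie in $\mathcal Q$.*

*Proof.* Let $C$ belong to the family $(C_b)_{b\in S}$ and let $x\in X$. The sections of $\det N_{C_b}$ coming from $\wedge^2T_bS$ generate this line bundle. As in prop. 1, they have obstructions in $H^2(X,\mathcal O)=H^1(X,\omega_X)^*$. These are given by integration over $C_b$, so they depend continuously on $b$.

Let $O$ be the span of all these obstructions. By continuity we can successively choose finitely many disjoint members, avoiding $C$ and $x$, whose obstructions span $O$. Do this twice, with disjoint results, and let $Y$ be the union of $C$ and all chosen members. Each of our sections on a component of $Y$ then extends to an unobstructed section of $\det N_Y$. By Serre's construction $I_Y\in\mathcal Q$. The inclusion $I_Y\to I_C$ is surjective at $x$. Thus $I_C\in\mathcal Q$, and products of ideals are quotients of tensor products. □

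**Claim 5.** *Sheaves supported in dimension at most one lie in $\mathcal Q$.*

*Proof.* Such a sheaf $\mathcal T$ lives on a compact complex subspace $B$ of dimension at most one, which is projective. Let $x\in B$. For each one-dimensional component of $B$ take a free curve meeting it at a smooth point with a different tangent. The nearby members meeting this component form a hypersurface in the parameter space, so we may choose one avoiding $x$.

Let $J$ be the product of the ideals of these curves. The complement of their union in $B$ is affine and contains $x$. There $\mathcal T$ is generated by algebraic sections, and each of them is induced by a homomorphism $J^n\mathcal O_B\to\mathcal T$ for large $n$. Now apply claim 4. □

**Claim 6.** *For a torsion-free sheaf $\mathcal K$ there are a vector bundle $E$ and a surjection $E\to\mathcal O$ such that the induced map $H^2(\mathcal K)\to H^2(\mathcal K\otimes E^*)$ vanishes.*

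*Proof.* Take $J$ from lemma 7. Enlarge $B$ by the zero set of $J$ and apply the lemma again to obtain $J'$. Choose surjections from vector bundles onto $J$ and $J'$, and let $E\to J+J'=\mathcal O$ be their sum. By the injectivity in lemma 7, the map
$$\operatorname{Ext}^1(\mathcal K,E\otimes\omega_X)\to\operatorname{Ext}^1(\mathcal K,\omega_X)$$
vanishes on both summands. It is Serre dual to the map in question. □

**Claim 7.** *The class $\mathcal Q$ is closed under extensions.*

*Proof.* Let $0\to\mathcal F'\to\mathcal G\to\mathcal F''\to0$ be exact, and let $V'\to\mathcal F'$ and $V''\to\mathcal F''$ be surjections from vector bundles. Let $\mathcal K$ be the kernel of the first. The obstruction to lifting the pulled-back class in $\operatorname{Ext}^1(V'',\mathcal F')$ to $\operatorname{Ext}^1(V'',V')$ lies in $H^2(\mathcal K\otimes V''^*)$. By claim 6 it vanishes after $V''$ is replaced by a suitable $V''\otimes E$. The lifted extension is a vector bundle mapping onto $\mathcal G$. □

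Suppose now that $\mathcal F$ is torsion-free of homological dimension at most one. By claim 5 there is a surjection $V\to\mathcal Ext^1(\mathcal F,\mathcal O)$ from a vector bundle. The obstruction to lifting it to $\operatorname{Ext}^1(\mathcal F,V^*)$ lies in $H^2(\mathcal F^*\otimes V^*)$. By claim 6 we may assume that it vanishes. We obtain an extension $0\to V^*\to V_0\to\mathcal F\to0$ with $\mathcal Ext^1(V_0,\mathcal O)=0$. So $V_0$ is locally free and $\mathcal F\in\mathcal Q$.

Next let $\mathcal F$ be any torsion-free sheaf. Let $\mathcal F_1\subset\mathcal F^{**}$ be the preimage of the maximal subsheaf of finite length in $\mathcal F^{**}/\mathcal F$. It has depth at least two, so there is a surjection $V\to\mathcal F_1$ from a vector bundle. The preimage $\mathcal G\subset V$ of $\mathcal F$ has finite colength. Hence it contains $JV$ for a product $J$ of ideals of free curves, and $\mathcal G/JV$ is supported in dimension at most one. By claims 4, 5 and 7 we have $\mathcal G\in\mathcal Q$, and therefore $\mathcal F\in\mathcal Q$.

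Finally, a sheaf as in the theorem is an extension of a torsion-free sheaf by a sheaf as in claim 5. □

**Corollary 3.** *Every coherent sheaf on a compact quotient $SL(2,\mathbb C)/\Gamma$ has a resolution of length at most three by holomorphic vector bundles.*

*Proof.* The translates of the curves $\Theta_\gamma$ are free. Their tangent lines at the base point span an $\operatorname{Ad}(\Gamma)$-invariant subspace of $\mathfrak g$, which equals $\mathfrak g$ by Zariski-density. Since there are no hypersurfaces [12], all torsion sheaves are supported in dimension at most one. □

**Corollary 4.** *On the twistor space of a compact self-dual four-manifold every torsion-free coherent sheaf has a finite resolution by holomorphic vector bundles. If the twistor space contains no hypersurface, this holds for all coherent sheaves.*

*Proof.* Every point lies on a twistor line, which has normal bundle $\mathcal O(1)^2$. Its small deformations are free, and those through a given point realize an open set of tangent directions. □
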